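\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\vvo}{\langle v_0\rangle}
\newcommand{\ain}{a^{\rm in}}
\newcommand{\aout}{a^{\rm out}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dv}{div}

\title[Partial and eventual regularity for the Landau equation]{Partial and eventual regularity for the inhomogeneous Landau equation with Coulomb and very soft potentials}
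\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with $\gamma\in[-3,-2)$, assuming only bounds on the mass, energy, and entropy densities. We prove that limits of smooth solutions obeying these bounds are H\"older continuous outside a closed set of kinetic dimension at most $55/4$, the ambient dimension being $14$. If the initial data has enough moments, singularities are confined to bounded velocities and to a bounded interval of time, and for $\gamma\ge -5/2$ they occur only over a closed null set of points $(t,x)$. The main tool is a De Giorgi iteration in which compensated integrability replaces velocity averaging, so that no upper bound on the diffusion matrix is needed.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Landau equation
\begin{equation}\label{e.Landau}
(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot J,
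\qquad
J=\int_{\R^3}a(v-v_*)\big(f_*\nabla_v f-f\,(\nabla_vf)_*\big)\,dv_*,
\end{equation}
in $(0,T)\times\T^3\times\R^3$. A star denotes evaluation at $v_*$, and
\[
a(w)=|w|^{\gamma}\big(|w|^2\Id-w\otimes w\big).
\]
Setting $\bar a=a*f$, $\bar b=\dv_v\bar a$, and $\bar c=-\dv_v\bar b$, the right hand side of \eqref{e.Landau} equals $\tr(\bar aD_v^2f)+\bar cf$. The case of physical interest is the Coulomb potential $\gamma=-3$, for which $\bar c=8\pi f$.

The short time theory for large data is well developed. Solutions with rough data were constructed by Henderson, Snelson, and Tarfulea \cite{HST2}. Henderson and Wang \cite{HW} proved uniqueness for data that is H\"older continuous in $x$ and has a logarithmic modulus in $v$, and the two conjectures that they posed have since been answered \cite{DW,W}. The larger question behind these works is what happens after a short time. The conditional regularity program, which began with Silvestre \cite{Si1}, addresses it under the hydrodynamic bounds
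\begin{equation}\label{e.H}
\int_{\R^3}f\,dv\ge\frac1\Lambda
\quad\text{and}\quad
\int_{\R^3}f\,(1+|v|^2+\log_+f)\,dv\le\Lambda
\qquad\text{for all }(t,x).
\end{equation}
When $\gamma\in(-2,0)$, these bounds imply that solutions with decaying data are bounded and smooth \cite{CSS,GIMV,HS}.

For very soft potentials, $\gamma\in[-3,-2)$, the same implication is a well-known open problem \cite{Si2,BM}. Here \eqref{e.H} is supercritical and bounds neither $\bar a$ nor $\bar c$. The known criteria assume control of a norm that is at least critical \cite{HST1,HST2,SS,GHS}. To our knowledge, no pointwise estimate for the inhomogeneous equation has been derived from \eqref{e.H} alone in this range.

We do not settle that problem. We show that the expected conclusion holds outside a small set in phase space, at all large velocities, and at all large times. Every result below is conditional on \eqref{e.H}.

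Throughout, $\gamma\in[-3,-2)$. In order to speak of solutions beyond a possible singularity, we also allow the regularized kernels
\begin{equation}\label{e.kernel}
a(w)=\kappa(w)\big(|w|^2\Id-w\otimes w\big),
\qquad \kappa(w)=(|w|^2+\delta^2)^{\gamma/2},\qquad \delta\in[0,1].
\end{equation}
When $\delta>0$, the mass density controls $\bar c$, so $\sup f$ cannot blow up while \eqref{e.H} holds. All of our estimates are independent of $\delta$.

A \emph{smooth solution} is a positive $C^\infty$ solution of \eqref{e.Landau} on $[0,T)\times\T^3\times\R^3$, with a kernel \eqref{e.kernel}, whose derivatives decay rapidly in $v$, locally uniformly in $t$. These are only qualitative requirements. A \emph{limit solution} is a weak $L^1_{\rm loc}$ limit of smooth solutions $f_n$, with $\delta_n\to0$, that satisfy \eqref{e.H} with a common $\Lambda$. Weak solutions are usually constructed by approximations of this kind \cite{L,V1}. The \emph{singular set} $\cS$ of a limit solution consists of the points having no neighborhood in which it agrees almost everywhere with a H\"older continuous function. It is relatively closed in $(0,T)\times\T^3\times\R^3$.

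\subsection{Partial regularity}

Define
\begin{equation}\label{e.exponents}
p_\gamma=\frac{15}2-\frac6{|\gamma|},
\qquad
\sigma_\gamma=\min\Big\{\frac1{|\gamma|},\ \frac{4-|\gamma|}{8}\Big(\frac52-\frac1{|\gamma|}\Big)\Big\},
\qquad
d_\gamma=6+2p_\gamma-12\sigma_\gamma.
\end{equation}
As $|\gamma|$ increases, $p_\gamma$ increases and $\sigma_\gamma$ decreases. In the Coulomb case,
\[
p_{-3}=\tfrac{11}2,\qquad \sigma_{-3}=\tfrac{13}{48},\qquad d_{-3}=\tfrac{55}4 .
\]
The kinetic cylinder $Q_r(z)$, defined in Section~\ref{s.notation}, has volume comparable to $r^{14}$. Our first result is proved in Section~\ref{s.partial}.

\begin{Theorem}\label{t.partial}
Fix $d>d_\gamma$ and a compact set $K\subset(0,T)\times\T^3\times\R^3$. The following hold for all sufficiently small $r>0$.
\begin{enumerate}
\item[(i)] Every smooth solution satisfying \eqref{e.H} obeys
\[
\Big|\Big\{z\in K:\ \sup_{Q_r(z)}f>r^{-6/|\gamma|}\Big\}\Big|\lesssim r^{14-d}.
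\]
\item[(ii)] For every limit solution, $\cS\cap K$ can be covered by $\lesssim r^{-d}$ kinetic cylinders of radius $r$.
\end{enumerate}
The constants and the range of $r$ depend only on $\gamma$, $\Lambda$, $d$, and $K$, and in (ii) also on $T$. In particular, $\cS$ has kinetic Hausdorff dimension at most $d_\gamma\le55/4$, and a limit solution is locally H\"older continuous on an open set of full measure.
\end{Theorem}

Scaling suggests that the best exponent obtainable from entropy production is $7-\gamma$. Both this number and $d_\gamma$ tend to $9$ as $\gamma\nearrow-2$.

\subsubsection{Strategy of the proof}

We show that $f$ is bounded in any cylinder where little entropy is produced. The difficulty is a cluster of particles with small temperature and density of order one. Such a cluster is compatible with \eqref{e.H} and makes $\bar a$ very large. Velocity averaging, which drives the usual kinetic De Giorgi iteration \cite{GIMV}, estimates the whole flux $J$ and so pays for the size of $\bar a$.

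However, collisions inside the cluster conserve its mass and momentum. We separate from $J$ the collisions between nearby velocities at which $f$ exceeds a level $k$. What remains is a linear operator with controlled coefficients. The excess $(f-k)_+$ then satisfies the balance laws of gas dynamics with controlled errors, and Serre's compensated integrability \cite{Se1,Se2} bounds its pressure in spacetime. The uncertainty principle bounds the same pressure from below in terms of the Fisher information. Together they give a gain of integrability (Lemma~\ref{l.gain}), which is the main new estimate.

The iteration alternates this with a localized entropy inequality. The two estimates live on different velocity scales. On a time scale $\tau$, momentum can be localized to a window of width $\tau^{1/|\gamma|}$, while entropy requires the possibly larger width $\tau^{\sigma_\gamma}$. In the Coulomb case, it is by keeping these scales distinct that we obtain $d_\gamma<14$.

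\subsection{Large velocities and large times}

For the next two results, we fix $N\ge6$ and assume that the initial data satisfies
\begin{equation}\label{e.moment}
\iint \vv^{q}f_{\rm in}\,(1+\log_+f_{\rm in})\,dv\,dx\le\Lambda_q,
\qquad q=64(N+28).
\end{equation}
For a limit solution, this is required of each $f_n$. We have not tried to optimize $q$. At positive times, \eqref{e.H} remains the only assumption.

\begin{Theorem}\label{t.velocity}
Assume \eqref{e.H} and \eqref{e.moment}.
\begin{enumerate}
\item[(i)] For each $t_1>0$ there is $R$, depending only on $\gamma$, $\Lambda$, $\Lambda_q$, $N$, and $t_1$, such that every smooth solution satisfies
\[
f(t,x,v)\le2\vv^{-N}\qquad\text{for }t_1\le t<T\text{ and }|v|\ge R.
\]
\item[(ii)] For a limit solution, the projection $\Sigma$ of $\cS$ onto $(0,T)\times\T^3$ is relatively closed, and $\sup_v\vv^Nf$ is locally bounded on its complement. If $\gamma\ge-5/2$, then $\Sigma$ has Lebesgue measure zero.
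\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{t.eventual}
There are $T_*$ and $C$, depending only on $\gamma$, $\Lambda$, $\Lambda_q$, and $N$, such that every smooth solution or limit solution satisfying \eqref{e.H} and \eqref{e.moment} obeys
\[
f(t,x,v)\le C\vv^{-N}\qquad\text{for all }T_*<t<T,
\]
and has no singular point with $t>T_*$. If $T=\infty$, then $f(t)$ converges in $L^1$ to a global Maxwellian.
\end{Theorem}

These are proved in Sections~\ref{s.velocity} and~\ref{s.eventual}. By Theorem~\ref{t.eventual} and the continuation criterion of \cite{GHS}, a smooth solution of the Landau--Coulomb equation that survives past $T_*$ cannot blow up as long as \eqref{e.H} persists. Weighted $L^\infty$ bounds are also the input for the higher regularity theory of \cite{HS,HST2}, which we do not repeat here.

\subsubsection{Strategy of the proofs}

Our regularity criterion degenerates only polynomially in $v$, so it applies wherever the tail of $f$ has sufficiently small mass. We bound this mass uniformly in time by coupling a moment to a weighted entropy, whose dissipation absorbs the singular part of the kernel. The weight grows like $|v|^q$ up to a large radius and linearly afterwards, which allows the energy to close the estimate. At bounded velocities, the criterion applies at late times because little entropy remains to be produced.

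\subsubsection{Related work}

The models for Theorem~\ref{t.partial} are the theorems of Scheffer \cite{Sch} and Caffarelli, Kohn, and Nirenberg \cite{CKN} for the Navier--Stokes equations. For the space homogeneous Landau equation, partial regularity is due to Golse, Gualdani, Imbert, and Vasseur \cite{GGIV} and Golse, Imbert, Ji, and Vasseur \cite{GIJV}. These are the closest works to ours. We take the truncated entropy from them, and Lemma~\ref{l.entropy} is a variant of the local entropy inequality in \cite{GIJV}. In their setting, the gain of integrability comes from the Sobolev inequality in $v$, which says nothing about concentration in $x$. Eventual regularity in the homogeneous Coulomb case was shown by Desvillettes, He, and Jiang \cite{DHJ}.

Guillen and Silvestre \cite{GS} later ruled out homogeneous blow-up by proving that the Fisher information decreases. No analogue is known in the presence of transport. For the inhomogeneous equation, a class of self-similar singularities is excluded in \cite{BGS}, and blow-up is known for $\gamma>\sqrt3$ \cite{BCGJVY}. Global smooth solutions exist for the Fermi--Dirac version of the Coulomb equation \cite{GH}, where the exclusion principle bounds $f$.

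\subsection{Two conjectures}

We expect that the following improvements hold. Both are weaker than full conditional regularity.

\begin{Conjecture}
Theorem~\ref{t.partial}.(ii) holds for every $d>7-\gamma$.
\end{Conjecture}

\begin{Conjecture}
The set $\Sigma$ in Theorem~\ref{t.velocity} has measure zero for every $\gamma\in[-3,-2)$.
\end{Conjecture}

Our argument loses because both of its velocity windows are wider than the kinetic scale $\tau^{1/2}$.

\subsection{Notation}\label{s.notation}

\subsubsection{Points and cylinders}

We write $z=(t,x,v)$ and $\T^3=\R^3/\Z^3$. For $\tau,S,\rho>0$, let
\[
Q^\rho_{\tau,S}(z_0)=\{z:\ t_0-\rho\tau<t<t_0,\ |x-x_0-(t-t_0)v_0|<\rho S\tau,\ |v-v_0|<\rho S\}.
\]
We omit $\rho$ when it equals $1$, and we set $Q_r=Q_{r^2,r}$. The volume of $Q_{\tau,S}$ is comparable to $\tau^4S^6$, and that of its projection onto $(t,x)$ is comparable to $\tau^4S^3$.

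A \emph{$(\tau,S)$-grid} is a family of cylinders $Q_{\tau,S}(z_i)$ whose base points form a product lattice with spacing $\tau/4$ in $t$, between $S\tau/8$ and $S\tau/4$ in $x$, and $S/4$ in $v$. The sets $Q^{1/2}_{\tau,S}(z_i)$ cover the whole space, and the sets $Q^4_{\tau,S}(z_i)$ have bounded overlap. If $t_0$ is a lattice time, those with $t_i\le t_0$ suffice to cover $\{t<t_0\}$.

\subsubsection{Truncations}

Let $\xi=\nabla_v\log f$. Given a level $k>0$, we set
\begin{gather*}
F=f\one_{\{f>k\}},\qquad g=(f-k)_+,\qquad u=(\sqrt f-\sqrt k)_+,\\
\ell=\log_+(f/k),\qquad \Phi=f\ell-g,\qquad P=F(1+\ell^2).
\end{gather*}
Then $u^2\le g\le F\le P$, $0\le\Phi\le P$, $\nabla_vg=F\xi$, and $4|\nabla_vu|^2=F|\xi|^2$. The derivative of $\Phi$ with respect to $f$ is $\ell$.

\subsubsection{Other notation}

We write
\[
\beta=|\gamma|-2\in(0,1],\qquad Y=\partial_t+v\cdot\nabla_x,\qquad w=v-v_*,\qquad \vv=\sqrt{1+|v|^2},
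\]
and $|\eta|_a^2=\eta\cdot a(w)\eta$. Unlabeled derivatives and convolutions are in $v$. The constants in $\lesssim$ may depend on $\gamma$, $\Lambda$, and the parameters fixed in the statement at hand.

We use the Gagliardo--Nirenberg and Hardy inequalities in the following form. If $\varrho=\|h\|_{L^2(\R^3)}^2$, $I=\|\nabla h\|^2_{L^2(\R^3)}$, and $\eps,\alpha\in[0,2]$, then
\begin{equation}\label{e.GN}
\int|h|^{2+2\eps}dv\lesssim\varrho^{1-\eps/2}I^{3\eps/2}
\qquad\text{and}\qquad
\sup_v\int\frac{h_*^2}{|w|^\alpha}\,dv_*\lesssim\varrho^{1-\alpha/2}I^{\alpha/2}.
\end{equation}
By extension, both also hold on a ball of radius $2$ if $I$ is the square of the full $H^1$ norm there.

\section{The $\eps$-regularity criterion}\label{s.eps}

In this section, $f$ is a smooth solution satisfying \eqref{e.H}. We first collect some bounds on the collision operator. We then state two local estimates and iterate them. Their proofs are postponed to Section~\ref{s.technical}.

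\subsection{Splitting the collision operator}

The density of entropy production is
\[
D(t,x,v)=\frac12f\int f_*|\xi-\xi_*|_a^2\,dv_*.
\]
By \eqref{e.H}, the total entropy $\iint f\log f$ is bounded above and below. Thus the H-theorem gives
\begin{equation}\label{e.Htheorem}
\int_0^T\!\!\iint D\,dv\,dx\,dt\lesssim1.
\end{equation}

Fix a radially nonincreasing $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. For $s\in(0,1)$, let $\ain=\chi(w/s)a$ and $\aout=a-\ain$. For $j=0,1,2$ and $w\ne0$,
\begin{equation}\label{e.kernel_bounds}
|\nabla^j\aout|\lesssim\max\{|w|,s\}^{-\beta-j}
\qquad\text{and}\qquad
|\nabla^j\ain|\lesssim|w|^{-\beta-j}\one_{\{|w|\le s\}}.
\end{equation}
We have $\dv a=-2\kappa w$, and $|w|^3\kappa$ is radially nondecreasing. Hence $-\partial_{ij}a_{ij}$ is a nonnegative measure that gives $B_s$ mass at most $8\pi s^{1-\beta}$. Since $\dv\ain=\chi(w/s)\dv a$, it follows that
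\begin{equation}\label{e.measure}
\partial_{ij}\ain_{ij}\text{ is a measure of total variation }\lesssim s^{1-\beta}.
\end{equation}
There is $\bar s\in(0,1/4]$, depending only on $\Lambda$, such that
\begin{equation}\label{e.elliptic}
\aout*f\gtrsim\vv^{-3}\Id\qquad\text{whenever }s\le\bar s.
\end{equation}
This is standard \cite{DV,Si1,GIJV}, and a proof is included in Appendix~\ref{a.elliptic}.

With $s=\bar s$, we have
\[
(\aout*f)\,\xi=(\dv\aout)*f+\int \aout f_*(\xi-\xi_*)\,dv_*.
\]
By \eqref{e.elliptic} and the Cauchy--Schwarz inequality, we obtain a pointwise form of Desvillettes' estimate \cite{D15}, with a cruder weight:
\begin{equation}\label{e.Fisher}
f|\xi|^2\lesssim\vv^6(f+D).
\end{equation}
Next, $|\{v:f>k\}|\le\Lambda/k$. If $B$ is a ball with $|B|\ge2\Lambda/k$, then $u$ vanishes on half of $B$, so the H\"older and Sobolev--Poincar\'e inequalities give
\begin{equation}\label{e.Poincare}
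\int_Bu^2\,dv\lesssim k^{-2/3}\int_BF|\xi|^2\,dv.
\end{equation}

Given $k$ and $s$, define
\begin{gather*}
J_{k,s}=F\int\ain F_*(\xi-\xi_*)\,dv_*,
\qquad
D_{k,s}=F\int F_*|\xi-\xi_*|^2_{\ain}\,dv_*,
\qquad
U=\int_{|w|\le s}\frac{F_*}{|w|^\beta}\,dv_*,\\
A=\aout*f+\ain*(f-F),
\qquad
b=(\dv\aout)*f+(\dv\ain)*\min\{f,k\}.
\end{gather*}
Note that $D_{k,s}\le2D$, and that $D_{k,s}$ is nonincreasing in $k$ and nondecreasing in $s$. We have
\begin{equation}\label{e.decomp}
\bar a=A+\ain*F,\qquad \bar b=b+(\dv\ain)*g,\qquad J_{k,s}=(\ain*F)\nabla g-F\,(\dv\ain)*g.
\end{equation}
Since $J=\bar a\nabla f-\bar bf$, this gives
\begin{equation}\label{e.split}
\one_{\{f>k\}}J=J_{k,s}+A\nabla g-Fb.
\end{equation}
Finally, if $s\le\bar s$ and $k\le s^{-3}$, then \eqref{e.kernel_bounds}--\eqref{e.elliptic} yield
\begin{equation}\label{e.Ab}
A\gtrsim\vv^{-3}\Id
\qquad\text{and}\qquad
|A|+s|\nabla A|+s|b|+s^2|\dv b|\lesssim s^{-\beta}.
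\end{equation}
Thus the linear part of \eqref{e.split} acts on velocity scale $s$ in a time of at least order $s^{2+\beta}$.

\subsection{The first step: two local estimates}

The first estimate holds at each fixed $(t,x)$.

\begin{Lemma}\label{l.entropy}
Let $\zeta=\zeta(v)\ge0$ be smooth, and let $\theta(v)=\sup_{B_s(v)}|\nabla\zeta|$. Then
\begin{multline*}
\int\zeta^2\ell\,\nabla\cdot J\,dv
+\frac14\iint FF_*|\zeta\xi-\zeta_*\xi_*|_{\ain}^2\,dv\,dv_*
+\frac12\int\zeta^2F\,\xi\cdot A\xi\,dv\\
\lesssim\int P\big(\zeta^2|\dv b|+\zeta\theta|b|+\theta^2|A|+\theta^2U\big)\,dv.
\end{multline*}
\end{Lemma}

The second is the gain of integrability. It does not involve the size of $\bar a$.

\begin{Lemma}\label{l.gain}
Fix $\eps\in(0,1/15]$ and let $\vartheta=(2-\beta-3\eps)/4\in[1/5,1/2)$. Suppose that $s\le\bar s$, $k\le s^{-3}$, $\tau=s^{2+\beta}$, and $4\tau<t_1<T$. Write $Q^\rho=Q^\rho_{\tau,s}(z_1)$ and
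\[
W=\int_{Q^4}\Big(\frac F\tau+D_{k,s}\Big)dz,
\qquad
\cI=\int_{Q^4}\Big(F|\xi|^2+\frac{u^2}{s^2}\Big)dz.
\]
Then
\begin{align}
\int_{Q^1}u^{34/15}\,dz&\lesssim s^{2/5}\,W^{8/15}\,\cI^{3/5},\label{e.gain1}\\
\int_{Q^1}u^{2+2\eps}\int_{|w|\le s}\frac{u_*^2}{|w|^\beta}\,dv_*\,dz&\lesssim s^{\vartheta}\,W^{4\vartheta/3}\,\cI^{1-\vartheta}.\label{e.gain2}
\end{align}
\end{Lemma}

\subsection{The second step: the De Giorgi iteration}\label{s.iteration}

Fix $\eps$ and $\vartheta$ as in Lemma~\ref{l.gain}, and parameters
\[
0<s\le S\le\bar s,\qquad \tau=s^{2+\beta},\qquad 0<k\le s^{-3}.
\]
Fix $z_0$ with $\tau<t_0<T$, and let $\lambda=\vvo^{-3}$. For $j\ge0$, set
\[
k_j=(2-2^{-j})k,\qquad s_j=2^{-j-5}s,\qquad \Omega_j=Q^{(1+2^{-j})/2}_{\tau,S}(z_0).
\]
A subscript $j$ indicates that a function is formed with level $k_j$ and radius $s_j$. Define
\begin{equation}\label{e.X}
X=s^{-3}\min\big\{k\tau^{15/2},\ (S^2k^\eps)^{3/\vartheta}\big\}
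\end{equation}
and the normalized quantities
\begin{gather*}
M_j=\frac1X\int_{\Omega_j}\frac{F_j}\tau\,dz,
\qquad
E_j=\frac1X\int_{\Omega_j}\Big(F_j|\xi|^2+\frac{u_j^2}{s_j^2}+D_{k_j,s_j}\Big)dz,\\
N_j=\frac1X\int_{\Omega_j}P_j\Big(\frac1\tau+\frac{U_j}{S^2}\Big)dz.
\end{gather*}
Observe that $E_{j+1}\le4E_j$.

\begin{Proposition}\label{p.iteration}
There is $C$, depending only on $\gamma$, $\Lambda$, and $\eps$, such that
\begin{align}
M_{j+1}+E_{j+1}&\le C^{j+1}\lambda^{-1}N_j,\label{e.it1}\\
M_{j+1}&\le C^{j+1}(M_j+E_j)^{8/15}E_j^{3/5},\label{e.it2}\\
N_{j+1}&\le C^{j+1}\big((M_j+E_j)^{17/15}+(M_j+E_j)^{1+\vartheta/3}\big).\label{e.it3}
\end{align}
Moreover, for each $n$ there is $c_n>0$, depending only on $n$ and $C$, such that
\begin{equation}\label{e.small}
M_n+E_n\le c_n\lambda^{15}
\qquad\Longrightarrow\qquad
f\le2k\ \text{ in }Q^{1/2}_{\tau,S}(z_0).
\end{equation}
\end{Proposition}

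\begin{proof}
After a translation and a Galilean change of variables, we may assume that $z_0=0$. The mass bound is unchanged, and $A\gtrsim\lambda\Id$ in $\Omega_0$.

\smallskip\noindent\textbf{Step 1: the entropy inequality.}
The velocity radii of $\Omega_j$ and $\Omega_{j+1}$ differ by $2^{-j-2}S\ge8s_j$. Hence there is a smooth cutoff $0\le\zeta\le1$ on $\{t\le0\}$ such that $\zeta(t,x,v_*)=1$ whenever $(t,x,v)\in\Omega_{j+1}$ and $|w|\le s_j$, such that $\zeta$ and $\theta$ vanish in $\{t<0\}\setminus\Omega_j$, and such that
\[
|Y\zeta|\lesssim2^j/\tau\qquad\text{and}\qquad\theta\lesssim2^j/S.
\]
We integrate $Y(\zeta^2\Phi_j)=\Phi_jY\zeta^2+\zeta^2\ell_j\nabla\cdot J$ over $\{t<0\}$. The integral of the left hand side is nonnegative. Lemma~\ref{l.entropy}, the bounds \eqref{e.Ab}, and $s\le S$ then give
\[
\int_{\Omega_{j+1}}\big(D_{k_j,s_j}+\lambda F_j|\xi|^2\big)\,dz\le C^{j+1}XN_j.
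\]
The remaining terms in \eqref{e.it1} are bounded using $u_{j+1}^2\le F_{j+1}\le P_j$ and $s^{-2}\le\tau^{-1}$.

\smallskip\noindent\textbf{Step 2: the gain of integrability.}
Let $\tau_j=s_j^{2+\beta}\le4^{-j-5}\tau$. Take a $(\tau_j,s_j)$-grid having $0$ as a lattice time, and keep the cylinders with $t_i\le0$ that meet $\Omega_{j+1}$. A point of an enlarged cylinder $Q^4_{\tau_j,s_j}(z_i)$ differs from a point of $\Omega_{j+1}$ by at most $4\tau_j$ in $t$, $13S\tau_j$ in $x$, and $5s_j$ in $v$. Thus the enlarged cylinders lie in $\Omega_j$.

We apply Lemma~\ref{l.gain} in each of them, with level $k_j\le s_j^{-3}$, and sum. In both \eqref{e.gain1} and \eqref{e.gain2}, the exponents of $W$ and $\cI$ add up to more than one. By bounded overlap, we may therefore replace $Q^1$ by $\Omega_{j+1}$, $W$ by $C^{j+1}X(M_j+E_j)$, and $\cI$ by $XE_j$.

On $\{f>k_{j+1}\}$ we have $u_j\gtrsim2^{-j}\sqrt f$. Consequently,
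\[
F_{j+1}\le C^{j+1}u_j^2,
\qquad
P_{j+1}\le C^{j+1}k^{-2/15}u_j^{34/15},
\qquad
P_{j+1}\le C^{j+1}k^{-\eps}u_j^{2+2\eps}.
\]
It follows that
\begin{align*}
\frac1{X\tau}\int_{\Omega_{j+1}}P_{j+1}\,dz
&\le C^{j+1}\,\frac{s^{2/5}X^{2/15}}{\tau k^{2/15}}\,(M_j+E_j)^{8/15}E_j^{3/5},\\
\frac1{XS^2}\int_{\Omega_{j+1}}P_{j+1}U_{j+1}\,dz
&\le C^{j+1}\,\frac{s^{\vartheta}X^{\vartheta/3}}{S^2k^\eps}\,(M_j+E_j)^{1+\vartheta/3}.
\end{align*}
By \eqref{e.X}, both fractions on the right are at most $1$. This proves \eqref{e.it2} and \eqref{e.it3}.

\smallskip\noindent\textbf{Step 3: concluding the proof.}
Let $y_j=\lambda^{-15}(M_j+E_j)$. Since $\vartheta\ge1/5$, the estimates \eqref{e.it1} and \eqref{e.it3} give
\[
y_{j+2}\le2C^{2j+3}y_j^{16/15}\qquad\text{whenever }y_j\le1.
\]
If $y_n$ is small enough, depending on $n$ and $C$, then $y_{n+2i}\to0$ as $i\to\infty$. Hence $f\one_{\{f>2k\}}$ has zero integral over $Q_{\tau,S}^{1/2}$.
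\end{proof}

We now convert \eqref{e.small} into a condition on the entropy production. The hypothesis below does not make $M_0$ small, since $M_0$ contains a factor $1/\tau$. We remove this factor with finitely many applications of \eqref{e.it2}.

\begin{Proposition}\label{p.criterion}
Fix $\sigma\in(0,\sigma_\gamma)$, $\nu>0$, and $R>0$. There is $\tau_0>0$, depending only on these, $\gamma$, and $\Lambda$, with the following property. Let $\tau\le\tau_0$, $S=\tau^\sigma$, and $k=\tau^{-3/|\gamma|}$. If $|v_0|\le R$, $\tau<t_0<T$, and
\begin{equation}\label{e.criterion}
\int_{Q_{\tau,S}(z_0)}\big(f\one_{\{f>k\}}+D\big)\,dz\le\tau^{p_\gamma+\nu},
\end{equation}
then $f\le2k$ in $Q^{1/2}_{\tau,S}(z_0)$.
\end{Proposition}

\begin{proof}
Let $s=\tau^{1/|\gamma|}$, so that $k=s^{-3}$. Since $\sigma<1/|\gamma|$, the ratio $S/s$ tends to infinity as $\tau\to0$. By \eqref{e.exponents}, we may choose $\eps$ so small that
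\[
\sigma\le\frac\vartheta2\Big(\frac52-\frac1{|\gamma|}\Big).
\]
Then $(S^2k^\eps)^{3/\vartheta}\ge\tau^{6\sigma/\vartheta}\ge k\tau^{15/2}$, and so $X=\tau^{p_\gamma}$.

For small $\tau$, the inequality \eqref{e.Poincare} applies in $B_S(v_0)$, with $k^{-2/3}=s^2$. Together with \eqref{e.Fisher} and \eqref{e.criterion}, this yields $E_0\lesssim\tau^\nu$, whence $E_j\lesssim4^j\tau^\nu$. Let $m_j=1+\tau^{-\nu}M_j$. Then $m_0\le2/\tau$, and \eqref{e.it2} gives $m_{j+1}\le C_jm_j^{8/15}$ with $C_j$ independent of $\tau$. Fix $n$ with $(8/15)^n\le\nu/2$. We obtain
\[
M_n+E_n\lesssim\tau^{\nu/2}.
\]
The conclusion follows from \eqref{e.small} once $\tau_0$ is small.
\end{proof}

\subsection{Proof of the local estimates}\label{s.technical}

\begin{proof}[Proof of Lemma~\ref{l.entropy}]
By \eqref{e.split},
\[
\int\zeta^2\ell\,\nabla\cdot J\,dv=-\int\big(J_{k,s}+FA\xi-Fb\big)\cdot\big(\zeta^2\xi+2\ell\zeta\nabla\zeta\big)\,dv.
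\]
The terms containing $A$ are at most
\[
-\frac12\int\zeta^2F\,\xi\cdot A\xi\,dv+2\int F\ell^2\theta^2|A|\,dv.
\]
The terms containing $b$ equal
\[
\int\zeta^2b\cdot\nabla g\,dv+2\int F\ell\zeta\,b\cdot\nabla\zeta\,dv,
\]
and they have the required bound after an integration by parts in the first integral.

It remains to treat $J_{k,s}$. Let $\Xi=\zeta\xi-\zeta_*\xi_*$. Expanding $|\Xi|^2_{\ain}$ and symmetrizing in $v$ and $v_*$, we find
\[
-\int\zeta^2\xi\cdot J_{k,s}\,dv
=-\frac12\iint FF_*|\Xi|^2_{\ain}+\frac12\iint(\zeta-\zeta_*)^2\,\nabla g\cdot\ain(\nabla g)_*.
\]
We integrate the last term by parts once in $v$ and once in $v_*$. The factor $(\zeta-\zeta_*)^2$ prevents any contribution from the diagonal, and \eqref{e.kernel_bounds} gives
\[
\big|\partial_{v_i}\partial_{v_{*j}}\big[(\zeta-\zeta_*)^2\ain_{ij}\big]\big|\lesssim\theta(v)^2|w|^{-\beta}\one_{\{|w|\le s\}}.
\]
Thus this term is $\lesssim\int\theta^2FU\,dv$.

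Finally, $\zeta(\xi-\xi_*)=\Xi+(\zeta_*-\zeta)\xi_*$, so that
\[
-2\int\ell\zeta\nabla\zeta\cdot J_{k,s}\,dv
=-2\iint FF_*\ell\,\nabla\zeta\cdot\ain\Xi-2\iint F\ell\,(\zeta_*-\zeta)\,\nabla\zeta\cdot\ain(\nabla g)_*.
\]
The first term on the right is at most $\frac14\iint FF_*|\Xi|_{\ain}^2+4\int\theta^2F\ell^2U\,dv$. After an integration by parts in $v_*$, the second is $\lesssim\int\theta^2F\ell U\,dv$. Adding these estimates proves the lemma.
\end{proof}

For the second lemma, we use Serre's compensated integrability inequality \cite{Se1}, in the form of \cite[Theorem~2.1]{Se2}. Let $\mathbf T$ be an integrable, compactly supported field of symmetric positive semidefinite $4\times4$ matrices on $\R^4$. If the divergence of each row $\mathbf T_i$ is a finite measure, then
\begin{equation}\label{e.Serre}
\int_{\R^4}(\det\mathbf T)^{1/3}\lesssim\prod_{i=0}^3\|\dv\mathbf T_i\|^{1/3},
\end{equation}
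where $\|\cdot\|$ denotes the total variation.

\begin{proof}[Proof of Lemma~\ref{l.gain}]
We use only the mass bound and the upper bounds in \eqref{e.Ab}, so we may assume that $z_1=0$. Fix a smooth cutoff $0\le\eta\le1$ that equals $1$ on $Q^2$, vanishes in $\{t<0\}\setminus Q^3$, and satisfies
\[
\tau|Y\eta|+s|\nabla\eta|+s^2|\nabla^2\eta|\lesssim1.
\]

\smallskip\noindent\textbf{Step 1: an equation for the excess.}
For any smooth convex $\Theta$,
\[
Y\Theta(f)\le\nabla\cdot\big(\bar a\nabla\Theta(f)-\bar b\,\Theta(f)\big)+\bar c\,\big(f\Theta'(f)-\Theta(f)\big).
\]
We let $\Theta$ increase to $(\,\cdot-k)_+$ and use \eqref{e.decomp}. This gives a nonnegative measure $\mu$ such that
\begin{equation}\label{e.excess}
Yg+\mu=\nabla\cdot\big(J_{k,s}+A\nabla g+G\big)+H,
\end{equation}
where
\[
G=k\one_{\{f>k\}}\,(\dv\ain)*g-gb
\qquad\text{and}\qquad
H=-k\one_{\{f>k\}}\big(\dv b+(\partial_{ij}\ain_{ij})*g\big).
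\]
From now on, we multiply $g$, $u$, and the right hand side of \eqref{e.excess} by $\one_{\{t<0\}}$. Since $g\ge0$, the equation remains valid, with a new nonnegative $\mu$ that includes the trace of $g$ at $t=0$. Using \eqref{e.measure}, \eqref{e.Ab}, $\|\dv\ain\|_{L^1}\lesssim s^{2-\beta}$, and $ks^{1-\beta}\le1/\tau$, we have
\begin{equation}\label{e.GH}
\int_{Q^3}\Big(\frac{|G|}s+|H|\Big)dz\lesssim\frac1\tau\int_{Q^4}F\,dz\le W.
\end{equation}

\smallskip\noindent\textbf{Step 2: balance of mass and momentum.}
Let $\psi$ be $\eta^2$ or $\eta^2v_i/s$. Testing \eqref{e.excess} with $\psi$ in the $v$ variable, we obtain, as distributions in $(t,x)$,
\begin{multline}\label{e.balance}
\partial_t\int\psi g\,dv+\nabla_x\cdot\int v\,\psi g\,dv+\int_v\psi\,d\mu\\
=\int\Big(gY\psi+g\,\nabla\cdot(A\nabla\psi)-G\cdot\nabla\psi+H\psi\Big)dv-\int J_{k,s}\cdot\nabla\psi\,dv.
\end{multline}
By \eqref{e.Ab} and \eqref{e.GH}, the first integral on the right has $L^1_{t,x}$ norm $\lesssim W$. For the second, we use the symmetry of collisions:
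\[
\int J_{k,s}\cdot\nabla\psi\,dv=\frac12\iint FF_*\big(\nabla\psi-(\nabla\psi)_*\big)\cdot\ain(\xi-\xi_*)\,dv\,dv_*.
\]
The integrand vanishes unless $v,v_*\in B_{4s}$. Moreover, the difference of gradients cancels the singularity of the kernel:
\[
|\nabla\psi-(\nabla\psi)_*|^2_{\ain}\lesssim s^{-4}|w|^{2-\beta}\one_{\{|w|\le s\}}\le\frac1\tau.
\]
Since $\int F_*\,dv_*\le\Lambda$, Young's inequality shows that this term also has $L^1_{t,x}$ norm $\lesssim W$.

Integrating \eqref{e.balance} in $(t,x)$ with $\psi=\eta^2$ now gives $\int\eta^2d\mu\lesssim W$. As $|\psi|\le3\eta^2$ for each of our choices, the measure term in \eqref{e.balance} always has total variation $\lesssim W$.

\smallskip\noindent\textbf{Step 3: compensated integrability.}
Consider the tensor
\[
\mathbf T(t,x)=\int(1,v)\otimes(1,v)\,\eta^2g\,dv.
\]
Its support is small, so we may view it as a tensor on $\R^4$. By Step 2, $\|\dv\mathbf T_0\|\lesssim W$ and $\|\dv\mathbf T_i\|\lesssim sW$ for $i=1,2,3$. Hence \eqref{e.Serre} yields
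\[
\iint(\det\mathbf T)^{1/3}\,dx\,dt\lesssim sW^{4/3}.
\]

We next bound the determinant from below. Let
\[
h=\eta u,\qquad \varrho(t,x)=\int h^2\,dv,\qquad I(t,x)=\int|\nabla h|^2\,dv.
\]
Then $\varrho\le\Lambda$ and $\iint I\,dx\,dt\lesssim\cI$. Where $\varrho>0$, let $\bar v$ be the mean of the probability density $h^2/\varrho$, and let $\Pi=\int(v-\bar v)\otimes(v-\bar v)h^2\,dv$. Since $h^2\le\eta^2g$, we have $\det\mathbf T\ge\varrho\det\Pi$. For every unit vector $e$,
\[
\varrho=-2\int e\cdot(v-\bar v)\,h\,\partial_eh\,dv\le2(e\cdot\Pi e)^{1/2}I^{1/2}.
\]
Therefore $\Pi\ge\varrho^2(4I)^{-1}\Id$, and we conclude that
\[
\iint_{\{\varrho>0\}}\frac{\varrho^{7/3}}I\,dx\,dt\lesssim sW^{4/3}.
\]

\smallskip\noindent\textbf{Step 4: interpolation.}
By H\"older's inequality, for any $\alpha\in(0,1/2)$,
\begin{equation}\label{e.Holder}
\iint\varrho^{7\alpha/3}I^{1-2\alpha}\,dx\,dt\lesssim\big(sW^{4/3}\big)^\alpha\,\cI^{1-\alpha}.
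\end{equation}
By \eqref{e.GN}, $\int h^{34/15}dv\lesssim\varrho^{14/15}I^{1/5}$. Thus \eqref{e.gain1} is the case $\alpha=2/5$ of \eqref{e.Holder}. Again by \eqref{e.GN},
\[
\iint\frac{h^{2+2\eps}h_*^2}{|w|^\beta}\,dv\,dv_*
\lesssim\varrho^{2-(\beta+\eps)/2}I^{(\beta+3\eps)/2}
\lesssim\varrho^{7\vartheta/3}I^{1-2\vartheta},
\]
where we used $\varrho\le\Lambda$ and $2-(\beta+\eps)/2>7/6>7\vartheta/3$. Since $h=u$ on $Q^2$, the case $\alpha=\vartheta$ gives \eqref{e.gain2}.
\end{proof}

\section{Partial regularity: Theorem~\ref{t.partial}}\label{s.partial}

We first record that a local bound implies local continuity.

\begin{Lemma}\label{l.Holder}
Let $f$ be a smooth solution satisfying \eqref{e.H}. Suppose that $f\le C_0$ in $\mathcal O\times B$, where $\mathcal O$ is an open set in $(t,x)$ and $B$ is an open ball. Then $f$ is H\"older continuous on compact subsets of $\mathcal O\times B$, with exponent and norm depending only on $\gamma$, $\Lambda$, $C_0$, and the sets.
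\end{Lemma}

\begin{proof}
On a compact subset, split the kernel with $s$ smaller than the distance to $\partial B$. By \eqref{e.kernel_bounds}--\eqref{e.elliptic}, the coefficients $\bar a$, $\bar b$, and $\bar c$ are bounded there, and $\bar a$ is uniformly elliptic. We have
\[
Yf=\nabla\cdot(\bar a\nabla f)-\bar b\cdot\nabla f+\bar cf.
\]
The theorem of Golse, Imbert, Mouhot, and Vasseur \cite{GIMV} applies to such equations with a bounded, measurable, uniformly elliptic matrix and a bounded drift. It bounds an interior H\"older norm by the $L^2$ norm of the solution and the $L^\infty$ norm of the source, which is $\bar cf$ here.
\end{proof}

In particular, if a subsequence of the $f_n$ defining a limit solution is uniformly bounded in a cylinder, then that cylinder does not meet $\cS$.

\begin{proof}[Proof of Theorem~\ref{t.partial}]
By \eqref{e.exponents}, we may choose $\sigma\in(0,\sigma_\gamma)$ and $\nu>0$ so that
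\[
2(4+6\sigma-p_\gamma-\nu)\ge14-d.
\]
Let $\tau=2r^2$ and $S=\tau^\sigma$. Since $\sigma<1/2$, we have $Q_r(z)\subset Q^{1/2}_{\tau,S}(z)$ for small $r$. Also, $2\tau^{-3/|\gamma|}\le r^{-6/|\gamma|}$. By Proposition~\ref{p.criterion}, every $z$ in the set in (i) satisfies
\[
\int_{Q_{\tau,S}(z)}(f+D)\,dz'>\tau^{p_\gamma+\nu}.
\]
For fixed $z'$, the set of $z$ with $z'\in Q_{\tau,S}(z)$ has measure $\lesssim\tau^4S^6$. By Chebyshev's inequality, Fubini's theorem, \eqref{e.H}, and \eqref{e.Htheorem}, the set in (i) has measure
\[
\lesssim\tau^{4+6\sigma-p_\gamma-\nu}\lesssim r^{14-d}.
\]

For (ii), let $K'$ be a compact neighborhood of $K$, and let $\mathcal B^n_r$ be the set in (i) for $f_n$ and $K'$. If $z\in K'$ lies outside $\mathcal B_r^n$ for infinitely many $n$, then $Q_r(z)$ does not meet $\cS$. Fatou's lemma gives
\begin{equation}\label{e.neighborhood}
\big|\{z\in K':Q_r(z)\cap\cS\neq\emptyset\}\big|\le\liminf_{n\to\infty}|\mathcal B_r^n|\lesssim r^{14-d}.
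\end{equation}
Now take an $(r^2,r)$-grid. If $Q_r(z_i)$ meets $\cS\cap K$, then $Q_{2r}(z)$ meets $\cS$ for every $z$ in the shifted cylinder $Q_r(t_i+r^2,x_i+r^2v_i,v_i)$. The shifted cylinders lie in $K'$, have bounded overlap, and have volume comparable to $r^{14}$. By \eqref{e.neighborhood}, there are $\lesssim r^{-d}$ such indices $i$.
\end{proof}

\section{Large velocities: Theorem~\ref{t.velocity}}\label{s.velocity}

The theorem rests on the following bound, which is uniform in time. We postpone its proof to Section~\ref{s.tails}.

\begin{Proposition}\label{p.tails}
Let $f$ be a smooth solution satisfying \eqref{e.H} and \eqref{e.moment}. Then, for all $V\ge1$,
\[
\sup_{0\le t<T}\iint_{\{|v|\ge V\}}f\,dv\,dx\lesssim V^{-q/8}.
\]
The implied constant depends only on $\gamma$, $\Lambda$, $q$, and $\Lambda_q$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{t.velocity}]
We begin with (i). Fix $s=S\le\bar s$ so that $\tau=s^{2+\beta}<t_1$, and take $\eps=1/15$. Given $z_0$ with $t_0\ge t_1$ and $|v_0|\ge4$, we use the iteration of Section~\ref{s.iteration} with $k=\vvo^{-N}$. Since $3\eps/\vartheta\le1$, we have $X\gtrsim k$.

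Let $\varrho=\int_{B_2(v_0)}f\,dv$ and $I=\int_{B_2(v_0)}f(1+|\xi|^2)\,dv$. Over $(t_0-\tau,t_0)\times\T^3$, Proposition~\ref{p.tails}, \eqref{e.Htheorem}, and \eqref{e.Fisher} give
\[
\iint\varrho\,dx\,dt\lesssim\vvo^{-q/8}
\qquad\text{and}\qquad
\iint I\,dx\,dt\lesssim\vvo^6.
\]
We have $P_0\lesssim k^{-1/6}f^{7/6}$. Applying \eqref{e.GN} to $\sqrt f$, and using $\varrho\le\min\{\Lambda,I\}$, we find
\[
\int_{B_S(v_0)}P_0(1+U_0)\,dv\lesssim k^{-1/6}\varrho^{11/12}I^{1/4}\big(1+\sqrt{\varrho I}\big)\lesssim k^{-1}\varrho^{1/4}I^{3/4}.
\]
H\"older's inequality yields $N_0\lesssim\vvo^{2N+6-q/32}$. Hence, by \eqref{e.it1} and the choice of $q$,
\[
M_1+E_1\lesssim\vvo^{2N+9-q/32}=\vvo^{-2}\lambda^{15}.
\]
If $|v_0|$ is large, then \eqref{e.small} applies, and $f(z_0)\le2\vvo^{-N}$ by continuity.

We turn to (ii). By (i) and Lemma~\ref{l.Holder}, the set $\cS\cap\{t>t_1\}$ is contained in $\{|v|\le R\}$. Since $\cS$ is relatively closed, so is $\Sigma$. The local bound on $\sup_v\vv^Nf$ away from $\Sigma$ follows from (i) and the compactness of $\overline{B_R}$.

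Now suppose that $\gamma\ge-5/2$. Then
\[
4+3\sigma_\gamma-p_\gamma\ge4+3\cdot\frac{63}{160}-\frac{51}{10}=\frac{13}{160},
\]
so we may fix $\sigma\in(0,\sigma_\gamma)$ and $\nu>0$ with $4+3\sigma>p_\gamma+\nu$. Fix $t_2\in(t_1,T)$. For small $\tau$, consider the finitely many cylinders of a $(\tau,\tau^\sigma)$-grid that meet $[t_1,t_2]\times\T^3\times\overline{B_R}$. Call one \emph{bad} for $f_n$ if \eqref{e.criterion} fails in it. By bounded overlap and \eqref{e.Htheorem}, there are $\lesssim\tau^{-p_\gamma-\nu}$ bad cylinders. Along a subsequence, they are the same for every $n$. By Proposition~\ref{p.criterion} and Lemma~\ref{l.Holder}, they cover $\cS\cap\{t_1<t<t_2\}$. Therefore
\[
|\Sigma\cap\{t_1<t<t_2\}|\lesssim\tau^{4+3\sigma-p_\gamma-\nu}.
\]
Letting $\tau\to0$ completes the proof.
\end{proof}

\subsection{A uniform bound on the tails: proof of Proposition~\ref{p.tails}}\label{s.tails}

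\begin{proof}[Proof of Proposition~\ref{p.tails}]
We may assume that $V$ is large. Write $e=\vv^2$, and define
\[
\phi(v)=\varphi(e)=e^{q/2}\Big(1+\frac e{V^2}\Big)^{(1-q)/2},
\qquad
\zeta^2=\phi\,\vv^{-3/2}.
\]
Uniformly in $V$, we have
\begin{equation}\label{e.weight}
\frac12\le\frac{e\varphi'}\varphi\le\frac q2,
\qquad
e^2|\varphi''|\lesssim\varphi,
\qquad
\phi\le\min\{\vv^q,\ V^{q-1}\vv\},
\end{equation}
and $\phi\gtrsim V^q$ when $|v|\ge V$. We use the radius $s=\bar s$ and the level $k=V^{-2q}$, and we set $L=(\log V)^2$. It suffices to show that
\begin{equation}\label{e.goal}
\cY(t):=\iint\big(\phi f+\zeta^2\Phi\big)\,dv\,dx\lesssim V^{7q/8}.
\end{equation}
By \eqref{e.moment}, $\cY(0)\lesssim L$. The transport term does not contribute to $\cY'$, so in Steps 1 to 3 we work at a fixed $(t,x)$. Let $\tilde U=\int_{|w|\le1}f_*|w|^{-1}\,dv_*$, and note that $U\le\tilde U$.

\smallskip\noindent\textbf{Step 1: the moment.}
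As in \cite{DV}, we have $\int\phi\,\nabla\cdot J\,dv=\iint ff_*\,\Gamma(v,v_*)\,dv\,dv_*$, where
\[
\Gamma=\tr(aD^2\phi)-4\kappa\,w\cdot\nabla\phi
=4\kappa\big[\varphi'(e)(e_*-e)+\varphi''(e)|v\times v_*|^2\big].
\]
First consider the pairs with $|w|\ge\frac14\max\{\vv,\langle v_*\rangle\}$. For these, $\kappa\lesssim\vv^{-2}$, and \eqref{e.weight} gives
\[
\Gamma\le-2\kappa\phi+C\phi\,\vv^{-4}e_*.
\]
By \eqref{e.H}, a fixed ball $B_{R_0}$ carries mass at least $1/(2\Lambda)$. If $v_*\in B_{R_0}$ and $|v|$ is large, then the pair is of this type and $\kappa\gtrsim\vv^{-3}$.

The remaining pairs form a symmetric set on which $\vv$ and $\langle v_*\rangle$ are comparable. There, the first expression for $\Gamma$ gives
\[
|\Gamma(v,v_*)+\Gamma(v_*,v)|\lesssim|w|^{-\beta}\phi\,\vv^{-2}.
\]
By the energy bound, these $v_*$ carry mass $\lesssim\vv^{-2}$. Altogether,
\begin{equation}\label{e.moment_ineq}
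\int\phi\,\nabla\cdot J\,dv+c\int\phi\,\vv^{-3}f\,dv\lesssim\int\phi f\big(\vv^{-4}+\vv^{-2}\tilde U\big)\,dv.
\end{equation}

\smallskip\noindent\textbf{Step 2: the weighted entropy.}
By \eqref{e.kernel_bounds}, \eqref{e.measure}, and the energy bound,
\[
|A|\lesssim1,\qquad|b|\lesssim\vv^{-1}+k,\qquad|\dv b|\lesssim\vv^{-2}+k.
\]
Also, $\theta\lesssim\zeta/\vv$. Lemma~\ref{l.entropy} and \eqref{e.elliptic} yield
\begin{equation}\label{e.weighted_entropy}
\int\zeta^2\ell\,\nabla\cdot J\,dv+c\int\phi\,\vv^{-9/2}F|\xi|^2\,dv
\lesssim\int\phi\,\vv^{-3/2}P\big(\vv^{-2}(1+\tilde U)+k\big)\,dv.
\end{equation}

\smallskip\noindent\textbf{Step 3: absorbing the errors.}
Cover $\R^3$ by unit balls $B$ whose doubles $2B$ have bounded overlap. Let $\omega$ and $\phi_B$ be the values of $\vv$ and $\phi$ at the center of $B$, and put
\[
\varrho=\int_{2B}f\,dv\lesssim\omega^{-2},
\qquad
y=\frac1\varrho\int_{2B}\big(f+F|\xi|^2\big)\,dv\ge1,
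\qquad
Z=1+y\,\omega^{-3/2}.
\]
The sum of the two coercive terms in \eqref{e.moment_ineq} and \eqref{e.weighted_entropy} is comparable to $\sum_BG_B$, where
\[
G_B=\phi_B\,\varrho\,\omega^{-3}Z.
\]
We have $f\le2u^2+2k$ and $P\lesssim Lf+u^{2+2/9}$. Applying \eqref{e.GN} to $u$ in $2B$, we obtain
\begin{equation}\label{e.ball}
\sup_B\tilde U\lesssim\omega^{-2}y^{1/2}+k
\qquad\text{and}\qquad
\int_BP\,dv\lesssim L\varrho\,y^{1/6}.
\end{equation}
Hence the contribution of $B$ to the right hand sides of \eqref{e.moment_ineq} and \eqref{e.weighted_entropy} is
\[
\lesssim\phi_B\varrho\Big[\omega^{-4}y^{1/2}+k+Ly^{1/6}\big(\omega^{-7/2}+\omega^{-11/2}y^{1/2}+k\omega^{-3/2}\big)\Big].
\]
Since $y\le\omega^{3/2}Z$, this is
\[
\lesssim L\omega^{-1/4}Z^{-1/3}G_B+LkG_B+Lk\,\phi_B\varrho.
\]
The first term can be absorbed by $G_B$ unless $\omega\lesssim L^4$ and $Z\lesssim L^3$, and in that case it is $\lesssim L^{4q+3}\varrho$. The second can be absorbed because $V$ is large. By \eqref{e.weight}, the third sums to $\lesssim LkV^{q-1}\lesssim1$. After summing over $B$ and integrating in $x$, we arrive at
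\begin{equation}\label{e.ODE}
\cY'+c\,\mathcal G\lesssim L^{4q+3}\lesssim V,
\qquad\text{where }\mathcal G=\int_{\T^3}\sum_BG_B\,dx.
\end{equation}

\smallskip\noindent\textbf{Step 4: concluding the proof.}
Let $V_1=V^{q/4}$. By \eqref{e.ball}, a ball with $\omega\lesssim V_1$ satisfies
\[
\int_B(\phi f+\zeta^2\Phi)\,dv\lesssim L\phi_B\varrho Z\lesssim LV_1^3G_B.
\]
In $\{|v|\ge V_1\}$, we use $\phi\le V^{q-1}\vv$, the energy bound, and $\int\Phi\,dv\lesssim L$, which follows from \eqref{e.H}. We obtain
\[
\cY\lesssim LV_1^3\,\mathcal G+LV^{q-1}V_1^{-1/2}.
\]
In view of \eqref{e.ODE}, we have $\cY'<0$ whenever $\cY$ exceeds a large multiple of $LV^{1+3q/4}+LV^{7q/8-1}$. Since $q\ge16$, this proves \eqref{e.goal}.
\end{proof}

\section{Eventual regularity: Theorem~\ref{t.eventual}}\label{s.eventual}

\begin{proof}[Proof of Theorem~\ref{t.eventual}]
We first consider a smooth solution. Let $\mathcal D(t)=\iint D\,dv\,dx$, and let $\cM$ be the global Maxwellian with the same total mass, momentum, and energy as $f$. The relative entropy
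\[
\cH(t)=\iint\big(f\log f-\cM\log\cM\big)\,dv\,dx
\]
is nonnegative and satisfies $\cH'=-\mathcal D$.

\smallskip\noindent\textbf{Step 1: small entropy production gives a global bound.}
We claim that there are $\eps_0>0$ and $C$ such that
\begin{equation}\label{e.good_time}
t\ge2\quad\text{and}\quad\int_{t-1}^t\mathcal D\le\eps_0
\qquad\Longrightarrow\qquad
f(t,x,v)\le C\vv^{-N}.
\end{equation}
By Theorem~\ref{t.velocity}.(i), we need only bound $f$ for $|v|\le R$. At a fixed $(t,x)$, let $m(k)=\int_{B_{R+1}}f\one_{\{f>k\}}\,dv$. On $\{f>4k\}$ we have $f\le4u^2$, so \eqref{e.Poincare} and \eqref{e.Fisher} give, for large $k$,
\[
m(4k)\lesssim k^{-2/3}\Big(m(k)+\int D\,dv\Big).
\]
Starting from $m\le\Lambda$ and applying this eleven times, we get $m(k)\lesssim k^{-7}+\int D\,dv$ for large $k$.

We now use Proposition~\ref{p.criterion} with $\sigma=1/4$ and $\nu=1/2$. Here $k\ge1/\tau$ and $p_\gamma+\nu\le6$. For any $z_0$ with $t_0=t$ and $|v_0|\le R$, the left hand side of \eqref{e.criterion} is $\lesssim\tau^7+\eps_0$. Choosing $\tau$ small and then $\eps_0$ small, we obtain \eqref{e.criterion}, and \eqref{e.good_time} follows.

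\smallskip\noindent\textbf{Step 2: small entropy production gives small relative entropy.}
We claim that for each $\eps>0$ there is $\eps_1\in(0,\eps_0]$, independent of the solution, such that
\begin{equation}\label{e.close}
t\ge4\quad\text{and}\quad\int_{t-3}^t\mathcal D\le\eps_1
\qquad\Longrightarrow\qquad
\cH(t-1)\le\eps.
\end{equation}
We argue by compactness, in the manner of \cite{D90}. If the claim fails, then after translations in time we have smooth solutions $f_n$ with $\int_{-3}^0\mathcal D_n\to0$ and $\cH_n(-1)>\eps$. By \eqref{e.good_time}, $f_n\le C\vv^{-N}$ for $t\in[-2,0]$. By Lemma~\ref{l.Holder}, a subsequence converges locally uniformly in $(-2,0)\times\T^3\times\R^3$ to a continuous function $f_\infty$ with mass density at least $1/\Lambda$.

Since $|J|^2\le2|\bar a|fD$, the fluxes tend to zero in $L^2$, and so $Yf_\infty=0$. Moreover,
\[
\int D\,dv=2\iint\kappa\,\big|w\times(\nabla_v-\nabla_{v_*})\sqrt{ff_*}\big|^2\,dv\,dv_*,
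\]
and $\kappa\ge\langle w\rangle^{\gamma}$ for every $\delta\in[0,1]$. Hence $f_\infty(v)f_\infty(v_*)$ is invariant under rotations of $w$ with $v+v_*$ held fixed. By Boltzmann's characterization of equilibria (see \cite{V2}), $f_\infty(t,x,\cdot)$ is a Maxwellian for each $(t,x)$. In particular, $\log f_\infty$ is a polynomial in $v$.

For $t\ne t'$ and any $x,x'\in\T^3$, free transport gives
\[
f_\infty(t,x,v)=f_\infty(t',x',v)\qquad\text{for all }v\in\frac{x-x'+\Z^3}{t-t'}.
\]
Polynomials that agree on a lattice are equal, so $f_\infty$ is a global Maxwellian. Since $N\ge6$, dominated convergence gives $\cH_n(-1)\to0$. This is a contradiction.

\smallskip\noindent\textbf{Step 3: concluding the proof.}
By \eqref{e.Htheorem}, the hypothesis of \eqref{e.close} holds at some time before $T_\eps:=C/\eps_1$, provided that $T>T_\eps$. Thus $\cH(t)\le\eps$ for all $t\ge T_\eps$. Taking $\eps=\eps_0$, we see that $\int_{t-1}^t\mathcal D\le\cH(t-1)\le\eps_0$ whenever $t\ge T_*:=T_{\eps_0}+1$. The pointwise bound follows from \eqref{e.good_time}. For general $\eps$, the Csisz\'ar--Kullback inequality gives
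\[
\|f(t)-\cM\|_{L^1}\lesssim\sqrt\eps\qquad\text{for }t\ge T_\eps.
\]

Finally, consider a limit solution. All the estimates above are uniform in $n$. By Lemma~\ref{l.Holder}, $f_n$ converges locally uniformly for $t>T_*$ to a locally H\"older continuous function. Along a subsequence, the Maxwellians $\cM_n$ converge as well. Hence both conclusions pass to the limit.
\end{proof}

\appendix

\section{The ellipticity bound \eqref{e.elliptic}}\label{a.elliptic}

By \eqref{e.H}, there is $R_0$ with $\int_{B_{R_0}}f\,dv\ge1/(2\Lambda)$. For any set $E\subset\R^3$ and any $k>1$,
\[
\int_Ef\,dv\le k|E|+\frac\Lambda{\log k}.
\]
Hence there is $\bar s\le1/4$ such that every set of measure at most $2\pi R_0\bar s^2$ carries mass at most $1/(4\Lambda)$.

Fix $v$ and a unit vector $e$. The points $v_*\in B_{R_0}$ at distance at least $\bar s$ from the line $v+\R e$ then carry mass at least $1/(4\Lambda)$. At such points, $|w|\ge|w\times e|\ge\bar s$. If $s\le\bar s$, it follows that
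\[
e\cdot\aout(w)e=\kappa(w)|w\times e|^2\gtrsim\vv^\gamma\ge\vv^{-3}.
\]
Integrating against $f_*$ gives \eqref{e.elliptic}.

\end{document}
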